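\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}\newcommand{\BZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\Ch}{\mathrm{Ch}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\End}{\mathrm{End}}\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Pic}{\mathrm{Pic}}\newcommand{\sgn}{\mathrm{sgn}}\newcommand{\ad}{\mathrm{ad}}
\newcommand{\vep}{\varepsilon}\newcommand{\wt}{\widetilde}\newcommand{\ol}{\overline}
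\newcommand{\pair}[1]{\langle #1\rangle}

\begin{document}
\title[Gross--Zagier formula for arbitrary correspondences]{A Gross--Zagier formula for arbitrary correspondences on Kuga--Sato varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the higher weight Gross--Zagier formula from Hecke operators to all algebraic self-correspondences of a Kuga--Sato variety, with no hypothesis on ramification, root numbers or central values. The new geometric input is that the exterior product of two CM cycles with the same CM field is algebraically equivalent to zero. We also prove the modularity conjecture on which Qiu's formula depends, and his rank conjecture. As an application, a nonzero central derivative gives, under the usual local conditions, a nonzero Griffiths class on every variety to which the holomorphic form is carried by a correspondence over $\BQ$.
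\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Gross--Zagier formulas in higher weight}
Fix an imaginary quadratic field $K$. Gross and Zagier \cite{GZ}, and in general Yuan, S.~Zhang and W.~Zhang \cite{YZZ}, expressed the central derivative of the $L$-function over $K$ of a weight 2 form $f$ as the height of the $f$-component of a CM divisor. This formula depends only on the motive of $f$. Indeed, by the Abel--Jacobi theorem, a correspondence acts on divisor classes of degree zero through its cohomology class.

In weight $2k\geq4$, CM divisors become CM cycles on a Kuga--Sato variety. The conjectures of Beilinson and Bloch predict that a homologically trivial correspondence still annihilates them, but this is open. The known formulas, listed in Table~\ref{tab}, do not treat general correspondences. Even the existence of the $f$-component is extracted from the computation of heights.

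\begin{table}[ht]
\centering\caption{}\label{tab}
\begin{tabular}{|l|l|l|}\hline
 & Setting & Operators\\ \hline
S.~Zhang \cite{Zha} & Heegner condition & Hecke\\ \hline
Lilienfeldt--Shnidman \cite{LS} & same, with infinity type & Hecke\\ \hline
Qiu \cite{Qiu} & all levels, given modularity & Hecke\\ \hline
Liu \cite{Liu} & compact Shimura curves & doubling kernel\\ \hline
This paper & all levels & arbitrary\\ \hline
\end{tabular}
\end{table}

\subsection{Results}
Let $k\geq2$, and let $Y$ be the Kuga--Sato variety of dimension $d=2k-1$ over the modular curve $X(N)$. We take $N$ divisible by the discriminant of $K$ and equal to a product of two coprime integers $\geq3$. Such $N$ are cofinal. Scholl's projector $\vep$ cuts out the cuspidal cohomology $H\subset H^d(Y(\BC),\BC)$. A correspondence $\Gamma\in\Ch^d(Y\times Y)$, defined over $\ol\BQ$, induces
$$[\Gamma]=\vep\circ\Gamma_*|_H\in\End(H).$$
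We write $\pair{\cdot,\cdot}$ for the Beilinson--Bloch height pairing.

\begin{thm}\label{A}
Let $Z,Z'$ be CM cycles on $Y$, both with CM by $K$.
\begin{enumerate}
\item The cycle $Z\times Z'$ on $Y\times Y$ is algebraically equivalent to zero.
\item For every $\Gamma\in\Ch^d(Y\times Y)$, the height $\pair{\Gamma_*Z,Z'}$ depends on $\Gamma$ only through $[\Gamma]$.
\end{enumerate}
\end{thm}

Let $\Omega$ be a finite order Hecke character of $K$, and $Z_\Omega$ the $\Omega$-isotypic CM cycle. Let $\cA$ be the set of cuspidal representations $\pi$ of $\GL_{2,\BQ}$ of weight $2k$ and central character $\Omega^{-1}|_{\BA^\times}$. With $\eta$ the quadratic character of $K$, put
$$\cL(\pi)=\binom{2k-2}{k-1}\frac{L'(1/2,\pi_K\otimes\Omega)}{2L(1,\eta)^2L(1,\pi,\ad)}.$$
Let $\alpha^\sharp_\pi$ be the normalized toric period on $\pi^\infty\otimes\wt\pi^\infty$. A partial trace of $[\Gamma]$ defines $\Gamma_\pi\in\pi^\infty\otimes\wt\pi^\infty$ (see \S\ref{formula}). If $\Gamma$ is defined over $\BQ$, this is just the endomorphism that $\Gamma$ induces on the vectors of level $N$ in $\wt\pi^\infty$. Our main result is the following.

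\begin{thm}\label{B}
For every $\Gamma\in\Ch^d(Y\times Y)$ and every $\Omega$,
$$\pair{\Gamma_*Z_\Omega,Z_{\Omega^{-1}}}=\frac1{|\GL_2(\BZ/N\BZ)|}\sum_{\pi\in\cA}\cL(\pi)\,\alpha_\pi^\sharp(\Gamma_\pi).$$
\end{thm}

For Hecke correspondences, this is the main theorem of \cite{Qiu} with its hypothesis removed. That hypothesis is a modularity conjecture, which Qiu proved when $L(1/2,\pi_K\otimes\Omega)=0$, and also when the condition
\begin{equation}\label{sign}
\epsilon(1/2,\pi_{K_p}\otimes\Omega_p)\Omega_p(-1)=1
\end{equation}
fails at two or more primes $p$. We prove it in all cases, together with his rank conjecture (Theorem~\ref{mod}).

Allowing all correspondences lets us move to other varieties. We need no Chow projector and no injectivity of Abel--Jacobi maps for this.

\begin{cor}\label{C}
Let $\pi\in\cA$ satisfy \eqref{sign} at all $p<\infty$, and assume $L'(1/2,\pi_K\otimes\Omega)\neq0$. Let $V$ be a smooth projective variety over $\BQ$. Suppose that a cycle $\Psi$ of codimension $d$ on $Y\times V$, defined over $\BQ$ and with rational coefficients, induces a nonzero map from the $\wt\pi$-part of $H$ to $H^d(V(\BC),\BC)$.

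Then $V_{\ol\BQ}$ has a homologically trivial cycle class of codimension $k$, with complex coefficients, which is not algebraically trivial and on which $\Gal(\ol\BQ/K)$ acts by $\Omega^{-1}$.
\end{cor}

\subsection{The method and its sources}
Each CM cycle lies in a single fibre of $Y$ and does not deform to nearby fibres. However, the product of two of them is a linear combination of graphs of isogenies. Each graph moves along a modular curve, and $\vep$ kills its limit at a cusp. This gives Theorem~\ref{A}(1). When $[\Gamma]=0$, we rewrite $\pair{\Gamma_*Z,Z'}$ as a height of $\vep\Gamma\vep$ against $Z\times Z'$. It then becomes a height on curves, where Abel's theorem applies.

The evaluation of heights for Hecke operators, including the constant in $\cL(\pi)$, is Qiu's, and we use it as stated in Theorem~\ref{Q}. Local indices, and the reduction to curves for algebraically trivial cycles, are due to Beilinson \cite{Bei} and Bloch \cite{Blo}. Lemma~\ref{taut} is a special case of a theorem of O'Sullivan \cite{OS}, and Lemma~\ref{cusp} is a variant of Scholl's analysis of the boundary \cite{Sch}.

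Graphs of isogenies are the generalized Heegner cycles of Bertolini, Darmon and Prasanna \cite{BDP}. Du \cite{Du} uses them in another way to prove that the generating series of Heegner cycles over $X_0(N)$ is modular in the Chow group. He also shows that, at level one, the Hecke action on CM cycles factors through the cuspidal Hecke algebra. Those results concern Hecke correspondences and are finer than statements about heights.

\subsection{What remains open}
One expects the height of CM cycles to depend only on their Abel--Jacobi classes, and to be positive. We prove neither statement. We also do not treat two different CM fields, for which there are no isogenies, or compact Shimura curves, which have no cusps. On the other hand, Theorem~\ref{A}(2) extends to odd weights, to generalized Heegner cycles and to fibres without CM (Theorem~\ref{gen}).

\subsection{Organization}
Section~2 fixes the objects and states the modularity theorem. Section~3 proves Theorem~\ref{A}(1). Section~4 treats heights and proves the other results.

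\subsection{Conventions}
We fix $K\subset\ol\BQ\subset\BC$. Unless stated otherwise, Chow groups are taken over $\ol\BQ$ with complex coefficients. The group $G=\GL_2(\BA^\infty)$ has the Haar measure with $\Vol(\GL_2(\widehat\BZ))=1$, and $f^\vee(g)=f(g^{-1})$. Global $L$-functions are complete. We often write $\pi$ for its finite part.

\section{CM cycles and correspondences}

\subsection{Kuga--Sato varieties and their cohomology}
Let $X=X(N)$ be the compact modular curve over $\BQ$ of full level $N$. Its field of constants is $\BQ(\mu_N)$. Write $E_x$ for the elliptic curve at a noncuspidal point $x$. For $n\geq1$, let $Y\to X$ be the canonical desingularization of the $n$-th fibre power of the universal generalized elliptic curve \cite{Del,Sch}. Put $d=n+1=\dim Y$. We take $n=2k-2$ whenever $k$ or a CM cycle appears.

The group
$$\mathfrak G=\bigl((\BZ/N\BZ)^2\rtimes\{\pm1\}\bigr)^n\rtimes S_n$$
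acts on $Y$ over $X$. Let $\sgn$ be its character that is trivial on translations and equals $-1$ on each inversion of one factor and on each transposition. Let $\vep$ be the associated idempotent. By \cite[Theorem 1.2.1]{Sch}, in Betti and $\ell$-adic cohomology,
\begin{equation}\label{scholl}
\vep H^i(Y_{\ol\BQ})=0\qquad(i\neq d),
\end{equation}
and $H=\vep H^d(Y(\BC),\BC)$ is the parabolic cohomology of weight $n+2$. Its Hodge types are $(d,0)$ and $(0,d)$.

Let $U\subset G$ be the principal congruence subgroup of level $N$, and $\cH_U$ its Hecke algebra. For $f\in\cH_U$, let $T_f$ be the Hecke correspondence inducing the operator $L_f^{\mathrm{coh}}$ of \cite[\S2.1.3]{Qiu}. It is defined over $\BQ$. By Eichler--Shimura,
\begin{equation}\label{ES}
H=\bigoplus_\pi\wt\pi^U\otimes M_\pi,\qquad [T_f]=\bigoplus_\pi\wt\pi(f)\otimes1 .
\end{equation}
Here $\pi$ runs over all cuspidal representations of weight $2k$ with central character of finite order, and $M_\pi$ is the sum of one line of each Hodge type. We use two standard facts.
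\begin{enumerate}
\item[(a)] The map $\cH_U\to\prod_\pi\End(\wt\pi^U)$ is surjective, since the nonzero $\wt\pi^U$ are distinct simple modules.
\item[(b)] Via an isomorphism $\BC\simeq\ol\BQ_\ell$, the $M_\pi$ are irreducible and pairwise nonisomorphic representations of $\Gal(\ol\BQ/\BQ)$ \cite{Del,Rib}.
\end{enumerate}

\subsection{CM cycles and their heights}\label{CM}
Suppose that $E_x$ has CM by $K$, and choose $\sqrt{-D}\in\End(E_x)$. The divisor
$$\mathrm{Graph}(\sqrt{-D})-E_x\times\{0\}-D(\{0\}\times E_x)$$
has class in $H^1(E_x)\otimes H^1(E_x)$. Take its $(k-1)$-fold exterior power and antisymmetrize under $S_n$. After scaling by a positive real number, this is a cycle $Z_x$ on $E_x^n$ of self-intersection $(-1)^{k-1}$. We also view $Z_x$ on $Y$. A \emph{CM cycle} is a linear combination of these cycles, with $K$ fixed.

As in \cite[\S2.2]{Qiu}, a point of infinite level fixed by $K^\times$ gives CM cycles $Z_g$ for $g\in G/U$. For compactly supported right $U$-invariant $f$, set
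$$Z_{\Omega,f}=\int_{K^\times\backslash\BA_K^{\infty,\times}}\sum_{g\in G/U}f(g)Z_{tg}\,\Omega(t)\,dt,\qquad Z_\Omega=Z_{\Omega,1_U},$$
where $dt$ has mass 1. By \cite[\S2.2.2]{Qiu}, for $f\in\cH_U$ and $\sigma\in\Gal(\ol\BQ/K)$,
\begin{equation}\label{equiv}
T_{f*}Z_\Omega=\Vol(U)Z_{\Omega,f^\vee},\qquad Z_\Omega^\sigma=\Omega(\sigma)^{-1}Z_\Omega .
\end{equation}

We recall the following from \cite[\S3.1]{Zha} and \cite[\S\S2.2.3--2.2.4]{Qiu}. Over the integers of any sufficiently large number field $F$, the variety $Y$ has a regular projective model $\cY$. A CM cycle $Z$ extends to a cycle $\cZ$ on $\cY$ that is cohomologically trivial on each irreducible component of each special fibre. Let $\widehat Z$ be $\cZ$ together with a Green current of curvature zero. For $W\in\Ch^k(Y)$ defined over $F$, put
$$\pair{W,Z}=\frac{(-1)^k}{[F:\BQ]}\,\widehat W\cdot\widehat Z,$$
using arithmetic intersection theory \cite{GS}. The result does not depend on the arithmetic extension $\widehat W$ of $W$. For all $W$ used below, Lemma~\ref{compare} gives a description that involves no model.

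\subsection{Modularity and rank}
As the level varies, the cycles $Z_{\Omega,f}$ form a smooth representation $CM(\Omega)$ of $G$. The normalized height $\Vol(U)\pair{\cdot,\cdot}$ is a $G$-invariant pairing between $CM(\Omega)$ and $CM(\Omega^{-1})$. Let $\ol{CM}(\Omega)$ be the quotient of $CM(\Omega)$ by the kernel of this pairing. Its central character is the restriction of $\Omega$. Put $\ol{CM}[\pi]=\Hom_G(\wt\pi,\ol{CM}(\Omega))$. The next theorem is \cite[Conjectures 2.3.1 and 2.3.10]{Qiu}, and is proved in \S\ref{pmod}.

\begin{thm}\label{mod}
For every $\Omega$, the following hold.
\begin{enumerate}
\item $\ol{CM}(\Omega)=\bigoplus_{\pi\in\cA}\wt\pi\otimes\ol{CM}[\pi]$.
\item For $\pi\in\cA$, we have $\dim\ol{CM}[\pi]\leq1$. Equality holds if and only if \eqref{sign} holds at all $p<\infty$ and $L'(1/2,\pi_K\otimes\Omega)\neq0$.
\end{enumerate}
\end{thm}

\subsection{Heights and derivatives}\label{formula}
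With the measures of \cite[\S2.4.1]{Qiu}, the form $\alpha_\pi^\sharp$ is the product over $p<\infty$ of
$$\frac{L(1,\eta_p)L(1,\pi_p,\ad)}{\zeta_p(2)L(1/2,\pi_{K_p}\otimes\Omega_p)}\int_{K_p^\times/\BQ_p^\times}(\pi_p(t)\phi_p,\wt\phi_p)\,\Omega_p(t)\,dt .$$
As a bilinear form it has rank at most 1. It is nonzero exactly when \eqref{sign} holds at all $p<\infty$ \cite{Tun,Sai,Wal}. We regard it as a linear form on $\End(\wt\pi^U)=\pi^U\otimes\wt\pi^U$.

\begin{thm}[{Qiu \cite[Theorems 2.4.3 and 2.4.5]{Qiu}}]\label{Q}
Assume that Theorem~\ref{mod}(1) holds for $\Omega$ and $\Omega^{-1}$.
\begin{enumerate}
\item For $f\in\cH_U$, we have $\pair{Z_{\Omega,f^\vee},Z_{\Omega^{-1}}}=\sum_{\pi\in\cA}\cL(\pi)\alpha_\pi^\sharp(\wt\pi(f))$.
\item The height induces a nondegenerate pairing between $\ol{CM}[\pi]$ and $\Hom_G(\pi,\ol{CM}(\Omega^{-1}))$. These spaces are linear quotients of $\pi$ and $\wt\pi$, and the pairing pulls back to $\cL(\pi)\alpha_\pi^\sharp$.
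\end{enumerate}
\end{thm}

Here (1) is the sum of Qiu's formulas over $\pi$.

It remains to define $\Gamma_\pi$. Since $K\subset\BQ(\mu_N)$, the scheme $Y_K$ has two connected components, which $\Gal(K/\BQ)$ exchanges. The cycles $Z_t$ with $t\in\BA_K^{\infty,\times}$ are conjugate over $K$, so they all lie on one component. Let $e^+$ be the diagonal of that component, and $e^-$ the diagonal of the other. For $A\in\End(H)$, let $\mathrm{tr}_\pi(A)\in\End(\wt\pi^U)$ be the trace over $M_\pi$ of the $(\pi,\pi)$-block of $A$ in \eqref{ES}. Define
$$\Gamma_\pi=\mathrm{tr}_\pi[\Gamma\circ e^+].$$

The map $\mathrm{tr}_\pi$ is invariant under conjugation by $\Gal(\ol\BQ/\BQ)$. If $\Gamma$ is defined over $\BQ$, it follows that $\mathrm{tr}_\pi[\Gamma\circ e^+]=\mathrm{tr}_\pi[\Gamma\circ e^-]=\frac12\mathrm{tr}_\pi[\Gamma]$. By (b) and Schur's lemma, we then have
\begin{equation}\label{overQ}
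[\Gamma]=\bigoplus_\pi\Gamma_\pi\otimes1\qquad(\Gamma\text{ defined over }\BQ).
\end{equation}

\section{Products of CM cycles}

Let $A$ be an elliptic curve over $\ol\BQ$, and let $\varphi:A\to E_x$ and $\varphi':A\to E_y$ be isogenies. Define
$$\delta(\varphi,\varphi')=(\vep\times\vep)\,(\varphi^n,\varphi'^{\,n})_*[A^n].$$
This is an $n$-cycle on $E_x^n\times E_y^n$, and so a cycle of codimension $d+1$ on $Y\times Y$.

\subsection{Inside the fibres}

\begin{lem}\label{taut}
Let $B$ be an abelian variety isogenous to a power of a CM elliptic curve. The subalgebra $R(B)\subset\Ch^*(B)$ generated by symmetric divisor classes injects into cohomology.
\end{lem}

\begin{proof}
Pullback by an isogeny is an isomorphism of Chow rings that preserves symmetric classes. So we may assume $B=A^r$, where $\mathcal O=\End(A)$ is an imaginary quadratic order. Symmetric divisor classes map isomorphically onto $\mathrm{NS}(B)_\BC=H^{1,1}(B)$. Write the class of $0\in A$ as $\kappa\,dz\wedge d\bar z$. Let $p_{ij}$ be the symmetric divisor class lifting $\kappa\,dz_i\wedge d\bar z_j$.

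For $c\in\mathcal O^r=\Hom(B,A)$, we have $c^*[0]=\sum c_i\bar c_jp_{ij}$. The square of this class is zero, because $\Ch^2(A)=0$. This is a polynomial identity in $c$ and $\bar c$ on a lattice in $\BC^r$. Comparing coefficients gives
$$p_{ij}p_{i'j'}=-p_{ij'}p_{i'j}\qquad\text{for all }i,j,i',j'.$$
So a monomial $p_{i_1j_1}\cdots p_{i_aj_a}$ is alternating in the $j$'s and in the $i$'s. Hence $R(B)$ is spanned by monomials with both index sequences strictly increasing. Their cohomology classes are linearly independent.
\end{proof}

\begin{prop}\label{span}
Let $E_x$ and $E_y$ have CM by $K$. Then $\vep Z_x=Z_x$ in $\Ch^*(E_x^n)$. In $\Ch^n(E_x^n\times E_y^n)$, the class $Z_x\times Z_y$ is a linear combination of the classes $\delta(\mathrm{id},\psi)$, where $\psi:E_x\to E_y$ runs over isogenies.
\end{prop}

\begin{proof}
The classes $Z_x$ and $Z_y$ lie in the algebras of Lemma~\ref{taut}. So does the graph of $\psi^n$, which is a transverse intersection of $n$ symmetric divisors. These algebras are stable under $\vep$, since torsion translations act trivially on the Chow ring of an abelian variety. It therefore suffices to work in cohomology.

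The space $\vep H^*(E_x^n)=\mathrm{Sym}^nH^1(E_x)$ is a sum of lines $L_x^a$ of Hodge type $(a,n-a)$, for $0\leq a\leq n$. By construction, the class of $Z_x$ is nonzero and fixed by $\vep$, so it spans $L_x^{k-1}$. As a correspondence, $Z_x\times Z_y$ thus maps $L_x^{k-1}$ to $L_y^{k-1}$. It kills the other lines and the kernel of $\vep$.

Fix an isogeny $\psi_0:E_x\to E_y$. Then $(\psi_0^n)_*$ maps each $L_x^a$ isomorphically onto $L_y^a$. For nonzero $\beta\in\End(E_x)$, the correspondence $\delta(\mathrm{id},\psi_0\beta)$ kills the kernel of $\vep$ and acts on $L_x^a$ as $\bar\beta^{a}\beta^{n-a}(\psi_0^n)_*$. The $n+1$ functions $\beta\mapsto\bar\beta^a\beta^{n-a}$ are linearly independent. So some combination of these correspondences is nonzero on $L_x^{k-1}$ and zero on the other lines. A multiple of it has the class of $Z_x\times Z_y$.
\end{proof}

\subsection{At the cusps}

\begin{lem}\label{cusp}
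Let $Y_c$ be the fibre of $Y_{\ol\BQ}$ over a cusp, and let $S$ be a variety over $\ol\BQ$. Then $\vep\times1$ annihilates $\Ch_*(Y_c\times S)$.
\end{lem}

\begin{proof}
The generalized elliptic curve at $c$ is an $N$-gon. Its $n$-th power is stratified by tori, indexed by the cells of the decomposition of $(\BR/N\BZ)^n$ into unit cubes. The canonical desingularization \cite[\S\S2--3]{Sch} blows up, in turn, the strict transforms of the closed strata belonging to cells of dimension $n,n-1,\dots,2$. Locally, each step blows up the vertex of a cone $x_1y_1=\dots=x_ry_r$ times a smooth factor. In toric terms, it is the star subdivision at the centres of those cells.

Thus $Y_c$ is stratified by tori $O_\tau$, indexed by the cells $\tau$ of the resulting triangulation. The group $\mathfrak G$ permutes them through its action on $(\BR/N\BZ)^n$ by integer translations, sign changes and permutations of the coordinates $u_1,\dots,u_n$. The character $\sgn$ is the determinant of this action. Every cell is $\mathfrak G$-conjugate to a face of the simplex with vertices
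$$0,\quad e_1,\quad \tfrac12(e_1+e_2),\quad\dots,\quad\tfrac12(e_1+\dots+e_n).$$

A face containing both or neither of $0,e_1$ is stable under $u_1\mapsto1-u_1$. After applying this reflection, any other face contains $0$ but not $e_1$. It is then stable under the exchange of $u_1$ and $u_2$, or under $u_1\mapsto-u_1$ if $n=1$. So each $O_\tau$ is stable under an element of sign $-1$. Hence $\vep[\ol{O_\tau}]=0$.

A torus is open in an affine space, so $\Ch_*(S)\to\Ch_*(O_\tau\times S)$ is surjective. By localization, $\Ch_*(Y_c\times S)$ is spanned by classes $[\ol{O_\tau}]\times b$ with $b\in\Ch_*(S)$. All of these are killed by $\vep\times1$.
\end{proof}

\subsection{Degeneration}

\begin{prop}\label{degen}
For all $n\geq1$, every $A$, and all $\varphi,\varphi'$, the cycle $\delta(\varphi,\varphi')$ is algebraically trivial on $Y\times Y$.
\end{prop}

\begin{proof}
Put $M=N\deg\varphi\deg\varphi'$. A level $M$ structure on $A$ gives a point $t_0$ on a connected component $C$ of $X(M)_{\ol\BQ}$. Let $C^\circ$ be the noncuspidal locus of $C$, and $\mathcal E$ its universal elliptic curve.

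Since $\mathcal E[M]$ is constant, $\ker\varphi$ extends to a constant subgroup of $\mathcal E$. The $N$-torsion of the quotient lies in the image of $\mathcal E[M]$, so it is constant too. The level structure of $x$ therefore extends to the quotient. We obtain a morphism $p:C\to X$ with $p(t_0)=x$, and a morphism $\Phi:\mathcal E^n\to Y$ over $p$ extending $\varphi^n$. In the same way, $\varphi'^{\,n}$ extends to $\Phi'$.

Push $[\mathcal E^n]$ forward by the resulting proper map to $C^\circ\times Y\times Y$. Let $\Xi$ be the closure of this cycle in $C\times Y\times Y$. Then
$$\Xi_*[t_0]=(\varphi^n,\varphi'^{\,n})_*[A^n].$$
The map $p$ is not constant, so some $t_1\in C$ maps to a cusp $c$. The class $\Xi_*[t_1]$ is supported on $Y_c\times Y$. By Lemma~\ref{cusp},
$$\delta(\varphi,\varphi')=(\vep\times\vep)\,\Xi_*([t_0]-[t_1]),$$
which is algebraically trivial.
\end{proof}

Propositions~\ref{span} and \ref{degen} prove Theorem~\ref{A}(1).

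\begin{rmk}
Algebraically trivial cycles are nilpotent for the exterior product \cite{Voe,Voi}. So some exterior power of every CM cycle is rationally trivial, as Voevodsky's conjecture predicts.
\end{rmk}

\section{Local indices and the height formula}

\subsection{Beilinson's local indices}
In this subsection and the next, cycles have rational coefficients unless stated otherwise. We rescale each $Z_x$ accordingly.

Let $F$ be a number field. For each finite place $v$, choose a prime $\ell_v$ different from its residue characteristic. For a smooth variety $V$ over $F$ and finite $v$, let $H_v^i(V,j)$ be the continuous \'etale cohomology $H^i(V_{F_v},\BQ_{\ell_v}(j))$. For infinite $v$, let it be the real Deligne--Beilinson cohomology of the corresponding complex variety.

The group $R_v=H^1_v(\operatorname{Spec}F,1)$ is $\BQ_{\ell_v}$ or $\BR$. We normalize it so that $u\in F^\times$ has class $\mathrm{ord}_v(u)$ or $-\log|u|_v$, respectively. Put
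$$P(F)=\operatorname{coker}\Bigl(F^\times\otimes\BQ\to\prod_vR_v\Bigr).$$

Let $V$ be smooth and projective. Call a cycle $a$ of codimension $p$ \emph{locally trivial} if its class in $H_v^{2p}(V,p)$ vanishes for every $v$. At infinite places this means homological triviality. The property is preserved by rational equivalence, by correspondences and by finite extensions of $F$.

Let $a,b$ be locally trivial, with disjoint supports and with codimensions adding up to $\dim V+1$. Choose $\gamma_a\in H_v^{2p-1}(V-|a|,p)$ whose boundary is the class of $a$ with supports. The local index $(a,b)_v\in R_v$ is the trace of $\gamma_a\cup\mathrm{cl}(b)$, where $\mathrm{cl}(b)$ is taken with support in $|b|$. We use the following properties; see \cite[\S\S2--4]{Bei} and \cite[Appendix B]{LL}.
\begin{enumerate}
\item[(B1)] The index is independent of $\gamma_a$ and symmetric in $a,b$.
\item[(B2)] The class $(a,b)\in P(F)$ of $((a,b)_v)_v$ depends only on the rational equivalence classes of $a$ and $b$. By the moving lemma, it is defined for all pairs of locally trivial classes.
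\item[(B3)] For a correspondence $\Theta$ and locally trivial $a,b$ of the appropriate codimensions, $(\Theta_*a,b)=(a,\Theta^*b)$.
\item[(B4)] For infinite $v$, the index is the contribution of $v$ to the arithmetic intersection number, computed with Green currents of curvature zero. For finite $v$, suppose that $b$ extends to a cycle $\mathfrak b$ on a regular projective model over $\mathcal O_{F_v}$, with zero $\ell_v$-adic class on that model. Then $(a,b)_v$ is the intersection number of $\mathfrak b$ with the closure of $a$.
\end{enumerate}

No conjecture is involved here. For (B2), a rationally trivial $a$ is the boundary of a higher Chow class on $V-|a|$. Its realizations serve as the $\gamma_a$, and its value on $b$ is a single element of $F^\times\otimes\BQ$. Property (B3) is the projection formula, applied to representatives in general position.

\begin{lem}\label{compare}
For $F$ large enough, a CM cycle $Z$ is locally trivial. If $W$ is locally trivial and disjoint from $Z$, then the indices $(W,Z)_v$ at finite places are rational, and
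$$\pair{W,Z}=\frac{(-1)^k}{[F:\BQ]}\Bigl(\sum_{v<\infty}(W,Z)_v\log\mathrm Nv+\sum_{v\mid\infty}(W,Z)_v\Bigr).$$
In particular, the height is Galois invariant, and it vanishes if $(W,Z)=0$ in $P(F)$.
\end{lem}

\begin{proof}
Since $Z=\vep Z$, it is homologically trivial by \eqref{scholl}. Let $v$ be finite, put $\ell=\ell_v$, and let $\cY_s$ be the special fibre at $v$. By proper base change, the class of $\cZ$ over $\mathcal O_{F_v}$ lies in $H^{2k}(\cY_s,\BQ_\ell(k))$. We show that it is zero.

For a proper scheme over a finite field, the geometric cohomology $H^i$ has weights at most $i$ \cite{Weil}. So $H^{2k-1}(\cY_{\bar s},\BQ_\ell(k))$ has no Frobenius coinvariants. Hence $H^{2k}(\cY_s,\BQ_\ell(k))$ injects into the Frobenius invariants of $H^{2k}(\cY_{\bar s},\BQ_\ell(k))$. In the latter space, the kernel of restriction to the irreducible components has negative weights, by the Mayer--Vietoris spectral sequence. The class of $\cZ$ is invariant and lies in this kernel, so it vanishes.

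Thus $Z$ is locally trivial, and (B4) gives the formula. The last assertions follow from transport of structure and the product formula.
\end{proof}

\subsection{Cohomological invariance}

\begin{lem}\label{abel}
Let $a$ be a locally trivial class of codimension $p$ on $V$. Suppose that $a=e_*a$ for a self-correspondence $e$ such that $e_*H^{2p-1}(V(\BC),\BQ)$ has no Hodge component of type $(p,p-1)$. Let $b$ be algebraically trivial of codimension $\dim V+1-p$. After enlarging $F$, the class $b$ is locally trivial and $(a,b)=0$.
\end{lem}

\begin{proof}
By linearity, assume $b=\Xi_*D$, where $D$ is a divisor of degree zero on a geometrically connected smooth projective curve $C$. For finite $v$, the group $\Pic^0(C)(F_v)$ has an $\ell_v$-divisible subgroup of finite index. So $D$ and $b$ are locally trivial. By (B3), $(a,b)=(\Xi^*a,D)$.

The morphism of Hodge structures
$$\Xi^*e_*:H^{2p-1}(V(\BC),\BQ(p))\to H^1(C(\BC),\BQ(1))$$
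is zero, by the assumption on types. Hence $\Xi^*a=\Xi^*e_*a$ has zero Abel--Jacobi image with rational coefficients. By Abel's theorem, $\Xi^*a=0$ in $\Pic(C)\otimes\BQ$. Now apply (B2).
\end{proof}

\begin{prop}\label{key}
Let $n\geq1$ and $[\Gamma]=0$. Then $\Gamma^\vep=\vep\circ\Gamma\circ\vep$ is locally trivial on $Y\times Y$. For every algebraically trivial $b$ of codimension $d+1$, we have $(\Gamma^\vep,b)=0$ once $F$ is large enough.
\end{prop}

\begin{proof}
Put $e=\vep\times\vep$. Since $\vep$ equals its transpose, $\Gamma^\vep=e_*\Gamma$. By \eqref{scholl} and the K\"unneth formula, the $e$-part of the geometric cohomology of $Y\times Y$ lies in degree $2d$. There it is $H\otimes H\simeq\End(H)$, and the class of $\Gamma^\vep$ corresponds to $[\Gamma]=0$.

At a finite place, the $e$-part of the Hochschild--Serre spectral sequence has only this one row. So $eH_v^{2d}(Y\times Y,d)$ injects into geometric cohomology. This proves local triviality. Since $eH^{2d-1}=0$ in Betti cohomology, Lemma~\ref{abel} gives the second assertion.
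\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}(2)]
We must show that $\pair{\Gamma_*Z,Z'}=0$ when $[\Gamma]=0$. The map $\Gamma\mapsto[\Gamma]$ is defined over the rationals, so by linearity we may take $\Gamma,Z,Z'$ with rational coefficients. Choose $F$ large enough.

View $\Theta=Z\times\Delta_Y$ as a correspondence from $Y\times Y$ to $Y$, where $\Delta_Y$ is the diagonal. Then $\Theta_*\Gamma^\vep=\Gamma^\vep_*Z$ and $\Theta^*Z'=Z\times Z'$. The classes $Z$, $Z'$ and $\Gamma^\vep$ are locally trivial, and $\vep$ fixes $Z$ and $Z'$. Applying (B3) to $\vep$ and then to $\Theta$, we get
\begin{equation}\label{refined}
(\Gamma_*Z,Z')=(\Gamma^\vep_*Z,Z')=(\Gamma^\vep,Z\times Z')=0\quad\text{in }P(F).
\end{equation}
The last equality holds by Theorem~\ref{A}(1) and Proposition~\ref{key}. Lemma~\ref{compare} completes the proof.
\end{proof}

\begin{rmk}
Equation \eqref{refined} says that all the local heights come from one element $u\in F^\times\otimes\BQ$. For a Hecke relation, the archimedean heights are CM values of higher Green functions \cite{Zha}. So we recover the algebraicity theorem for points with the same CM field \cite{Via,BEY}. We also identify the valuation of $u$ at every finite place as an intersection number.
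\end{rmk}

\subsection{Proof of Theorem~\ref{mod}}\label{pmod}
Put $\mathcal V=\ol{CM}(\Omega)$. An element of $\mathcal V^U$ is represented by a CM cycle on $Y$. By invariance of the pairing, it is zero if it is orthogonal to $CM(\Omega^{-1})^U$.

Suppose that $f\in\cH_U$ acts as zero on every $\wt\pi^U$ in \eqref{ES}. Then $[T_f]=0$, so $f$ acts as zero on $\mathcal V^U$ by Theorem~\ref{A}(2). By (a), $\mathcal V^U$ is a module over the semisimple algebra $\prod_\pi\End(\wt\pi^U)$. This holds for a cofinal set of levels $U$.

Let $W\simeq\wt\pi^U$ be a simple submodule of $\mathcal V^U$, and let $\mathcal W$ be the representation of $G$ that it generates. Then $\mathcal W^U=W$. For $U'\subset U$ in our cofinal set, $\mathcal W^{U'}=\cH_{U'}W$ is semisimple. Each of its simple summands is generated by the image of $W$, and so has nonzero $U$-invariants. As $W$ is simple, there is just one summand.

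Hence $\mathcal W$ is irreducible. Since $\mathcal W^U\simeq\wt\pi^U\neq0$, we have $\mathcal W\simeq\wt\pi$. The central character forces $\pi\in\cA$. These subrepresentations span $\mathcal V$, which proves (1) for every $\Omega$.

Theorem~\ref{Q} now applies. By its second part, $\dim\ol{CM}[\pi]$ is the rank of the bilinear form $\cL(\pi)\alpha_\pi^\sharp$. The properties of $\alpha_\pi^\sharp$ recalled in \S\ref{formula} give (2). \qed

\subsection{Proof of Theorem~\ref{B}}
Write $h(\Gamma)=\pair{\Gamma_*Z_\Omega,Z_{\Omega^{-1}}}$. By Galois invariance of the height and \eqref{equiv}, $h(\Gamma^\sigma)=h(\Gamma)$ for $\sigma\in\Gal(\ol\BQ/K)$. Also $h(\Gamma\circ e^+)=h(\Gamma)$ and $h(\Gamma\circ e^-)=0$ for every $\Gamma$.

With the Haar measure of mass 1, form the finite average
$$\Gamma'=2\int_{\Gal(\ol\BQ/\BQ)}(\Gamma\circ e^+)^\sigma\,d\sigma .$$
The integrand is $\Gamma^\sigma\circ e^+$ if $\sigma$ fixes $K$, and $\Gamma^\sigma\circ e^-$ otherwise. Therefore $h(\Gamma')=h(\Gamma)$. Moreover, $\Gamma'$ is defined over $\BQ$, and
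$$\Gamma'_\pi=\tfrac12\mathrm{tr}_\pi[\Gamma']=\mathrm{tr}_\pi[\Gamma\circ e^+]=\Gamma_\pi .$$

By (a), choose $f\in\cH_U$ with $\wt\pi(f)=\Gamma_\pi$ for all $\pi$ in \eqref{ES}. Then $[\Gamma']=[T_f]$ by \eqref{overQ}. Theorem~\ref{A}(2), equation \eqref{equiv} and Theorem~\ref{Q}(1) give
$$h(\Gamma)=h(T_f)=\Vol(U)\sum_{\pi\in\cA}\cL(\pi)\alpha_\pi^\sharp(\Gamma_\pi).$$
Finally, $\Vol(U)=|\GL_2(\BZ/N\BZ)|^{-1}$. \qed

\subsection{Proof of Corollary~\ref{C}}
Since $k\geq2$, the space $H$ has no component of type $(k,k-1)$. By Lemmas~\ref{abel} and \ref{compare}, an algebraically trivial class on $Y$ has height zero against every CM cycle.

We may replace $N$ by a multiple and compose $\Psi$ with the trace correspondence, which is surjective on $\wt\pi$-parts. So we may assume that $\alpha_\pi^\sharp\neq0$ on $\End(\wt\pi^U)$.

The kernel of $\Psi_*$ on $\wt\pi^U\otimes M_\pi$ is Galois stable. By (b), it has the form $W\otimes M_\pi$ with $W\neq\wt\pi^U$. So this summand contains a holomorphic $d$-form $\omega$ with $\Psi_*\omega\neq0$. In particular $\dim V\geq d$. Let $L$ denote intersection with an ample class defined over $\BQ$, and put
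$$\Theta={}^t\Psi\circ L^{\dim V-d}\circ\Psi\in\Ch^d(Y\times Y).$$
As $\Psi_*\omega$ is a nonzero holomorphic form,
$$\int_Y\Theta_*\omega\wedge\bar\omega=\pm\int_VL^{\dim V-d}\,\Psi_*\omega\wedge\ol{\Psi_*\omega}\neq0 .$$
Thus $\Theta_\pi\neq0$, by \eqref{overQ}.

The algebra $\End(\wt\pi^U)$ is simple. By (a), there are $f_1,f_2\in\cH_U$ that kill all other summands of \eqref{ES} and satisfy
$$\alpha_\pi^\sharp\bigl(\wt\pi(f_2)\Theta_\pi\wt\pi(f_1)\bigr)\neq0 .$$
Put $\Gamma=T_{f_2}\circ\vep\circ\Theta\circ\vep\circ T_{f_1}$. Theorem~\ref{B} gives $\pair{\Gamma_*Z_\Omega,Z_{\Omega^{-1}}}\neq0$, so $\Gamma_*Z_\Omega$ is not algebraically trivial.

This class is the image under a correspondence of $\Psi_*T_{f_1*}Z_\Omega\in\Ch^k(V)$. The latter is therefore not algebraically trivial either. It is homologically trivial, and by \eqref{equiv} it has the required Galois action. \qed

\subsection{Other weights and other fibres}
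Let $n\geq1$ be arbitrary, and let $A$ be any elliptic curve over $\ol\BQ$. For an isogeny $\varphi:A\to E_x$, put
$$\Delta_\varphi=(\vep\times1)(\varphi^n,\mathrm{id})_*[A^n]\in\Ch^{n+1}(Y\times A^n).$$
When $A$ has CM, these are generalized Heegner cycles in the sense of \cite{BDP}.

\begin{thm}\label{gen}
Let $\Gamma$ have rational coefficients, with $[\Gamma]=0$. For $F$ large enough, $\Delta_\varphi$ and $\Delta_{\varphi'}$ are locally trivial, and
$$\bigl((\Gamma\otimes1)_*\Delta_\varphi,\Delta_{\varphi'}\bigr)=0\quad\text{in }P(F).$$
\end{thm}

\begin{proof}
The graph of $\varphi^n$ is stable under the diagonal action of $\{\pm1\}^n\rtimes S_n$. So $\Delta_\varphi$ is fixed by $\vep\times\vep_A$, where $\vep_A$ is the sign projector for this group on $A^n$. This projector cuts out $H\otimes\mathrm{Sym}^nH^1(A)$, which lies in degree $2n+1$. Hence $\Delta_\varphi$ is homologically trivial. Its class at a finite place lies in $H^1(F_v,M)$, where $M$ is the $\ell_v$-adic realization of this space, twisted by $n+1$.

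By \cite{Car} and the Ramanujan bound, the realization of $H$ is pure for the monodromy filtration. So is $H^1(A)$. Thus $M$ and $M^\vee(1)$ are pure of weight $-1$ in this sense, and neither has Galois invariants. Local duality and the Euler characteristic formula give $H^1(F_v,M)=0$. This proves local triviality.

The map $\Gamma\mapsto(\Gamma\otimes1)_*\Delta_\varphi$ is induced by a correspondence from $Y\times Y$ to $Y\times A^n$. In terms of the projections of $Y\times Y\times A^n$, its transpose sends $\Delta_{\varphi'}$ to
$$p_{12*}(p_{13}^*\Delta_\varphi\cdot p_{23}^*\Delta_{\varphi'})=\delta(\varphi,\varphi').$$
As in \eqref{refined}, the pairing equals $(\Gamma^\vep,\delta(\varphi,\varphi'))$. It vanishes by Propositions~\ref{degen} and \ref{key}.
\end{proof}

\end{document}
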